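\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill $\square$\medskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tcX}{\widetilde{\mathcal{X}}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\gd}{\gamma d}
\newcommand{\pd}{\partial}
\newcommand{\pdol}{\overline{\partial}}

\title{Deformations of K\"ahler manifolds of $\Gamma$-dimension two}
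\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves that the $\Gamma$-dimension, the dimension of the Shafarevich variety, is constant in any family of compact K\"ahler manifolds having a member of $\Gamma$-dimension at most two. This settles the conjecture of Campana and Claudon on deformation invariance for all K\"ahler threefolds. Nothing is assumed about the fundamental group. The main tool is a holomorphic structure on the bundle of square integrable holomorphic forms on the universal covers.
\end{abstract}

\section{Introduction}

\subsection{Philosophy}
This paper concerns the compact subvarieties of the universal cover $\tX$ of a compact K\"ahler manifold $X$, and what happens to them when $X$ is deformed. Campana \cite{Ca94} and Koll\'ar \cite{Ko93} showed that there is a largest compact irreducible subvariety through a very general point of $\tX$. Its codimension is the $\Gamma$-dimension $\gd(X)$, which does for the fundamental group what the Kodaira dimension does for the canonical bundle.

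Koll\'ar asked how these subvarieties vary in families \cite[\S18.4]{Ko95}, and Campana and Claudon conjectured that $\gd$ is constant in K\"ahler families \cite[Conj.~2]{Cl}. Compact subvarieties pass easily from the general member of a family to a special one. The trouble is to make them go the other way, because their deformations can be obstructed.

For the values $0$ and $1$ the fundamental group decides the matter. The value is $0$ when the group is finite and, by a theorem of Siu \cite{Siu}, it is $1$ when the group is commensurable with an infinite surface group. The value $2$ cannot be read off from the group (Example \ref{ex.group}). Something else must carry the information from one member of the family to the next. We use the square integrable holomorphic $2$-forms on $\tX$. They survive deformation because $L^2$ cohomology is topological, and they detect compact subvarieties because they vanish at infinity.

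\subsection{Overview of the paper}
Our main result is Theorem \ref{thm.main}:
\begin{quote}
{\it If one member of a family of compact K\"ahler manifolds has $\Gamma$-dimension at most two, then all members have the same $\Gamma$-dimension.}
\end{quote}
The manifolds may have any dimension. The conjecture for threefolds follows (Corollary \ref{cor.three}). We do not prove it for families of dimension at least four all of whose members have $\gd\ge3$.

Section \ref{sect.gamma} recalls the $\Gamma$-reduction and the obstruction to deforming its fibres. Section \ref{sect.base} shows that when $\gd(X)=2$, either the fundamental group has a simple form which settles the question, or a covering $\hY$ of the base carries nonzero $L^2$ holomorphic $2$-forms.

In Section \ref{sect.forms} we prove that the $L^2$ holomorphic $2$-forms on an infinite universal cover have a common factor: at each point there is a covector $\eta\ne0$ with
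$$
\eta\wedge\alpha=0\qquad\hbox{for all such }\alpha.
$$
Two independent common factors force $\gd\le2$. A single one defines a foliation. In Section \ref{sect.fam} the forms, and with them the foliation, are made to vary holomorphically in the family. We show that the holonomy of the foliation is real to leading order. A nonzero obstruction would then impose on the forms on $\hY$ a differential condition which they cannot satisfy.

\subsection{Relation to the Shafarevich conjecture}
If $\tX$ is holomorphically convex, as Shafarevich conjectured, the $\Gamma$-reduction is a holomorphic map. In general it is only known to be almost holomorphic, and a counterexample to holomorphic convexity in dimension two has been announced \cite{OAI}. Points of indeterminacy make it hard to control the obstruction near special fibres. We avoid this by computing the obstruction only near one general fibre. All the global information comes from the Hilbert space of forms.

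\subsection{Relation to other work}
The closest earlier work is Claudon's \cite{Cl}. He obtained invariance for surfaces and treated threefolds that are not of general type, relying in part on a statement about orbifold surfaces later proved in \cite{CC}. Threefolds of general type remained open.

Deng, Mese and Wang \cite{DMW} proved invariance when the fundamental group has a rigid integral reductive representation with finite kernel. They also proved lower semicontinuity in projective families with linear fundamental group, which gives the linear case of a conjecture of de Oliveira, Katzarkov and Ramachandran \cite{dOKR}. Their methods use finite dimensional representations, of which there may be very few in our setting.

We use $L^2$ Hodge theory as developed by Atiyah \cite{At} and Gromov \cite{Gr}. The idea of bounding $\gd$ by means of $L^2$ holomorphic forms is Campana's \cite{Ca95}, following Gromov, and Lemma \ref{lem.compact} is a version of it. The obstruction in \S\ref{ssect.obs} is Horikawa's \cite{Ho}. The use of the minimal model program in Section \ref{sect.base} follows \cite{CC}. Proposition \ref{prop.sweep} is in the spirit of Andreotti's finiteness theorem for pseudoconcave spaces, and its proof uses Borel's growth lemma.

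\section{The $\Gamma$-dimension}
\label{sect.gamma}

\subsection{The $\Gamma$-reduction}
Let $X$ be a connected compact K\"ahler manifold of dimension $n$ with fundamental group $\Gamma$. By \cite{Ca94,Ko93} there is a meromorphic map $f:X\dashrightarrow Y$ onto a compact K\"ahler manifold, the {\sf $\Gamma$-reduction}, such that
\begin{enumerate}
\item $f$ restricts to a proper submersion $X^\circ\to Y^\circ$ with connected fibres between Zariski open sets;
\item an irreducible subvariety through a very general point is contracted by $f$ if and only if the fundamental group of its normalisation has finite image in $\Gamma$.
\end{enumerate}

\begin{defin}
The {\sf $\Gamma$-dimension} of $X$ is $\gd(X):=\dim Y$.
\end{defin}

Thus $\gd(X)\le p$ if and only if some non-empty open subset of $\tX$ is covered by compact irreducible subvarieties of dimension at least $n-p$.

The fundamental group of a general fibre maps onto a finite normal subgroup $N\subset\Gamma$. Put $G=\Gamma/N$, and let $\tX^\circ\subset\tX$ be the preimage of $X^\circ$. The map $\tX^\circ\to Y^\circ$ factors as
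$$
\tX^\circ\stackrel{\hf}{\longrightarrow}\hY^\circ\longrightarrow Y^\circ,
$$
where $\hf$ is a proper submersion with connected fibres and the second map is a Galois covering with group $G$.

\subsection{Families}
A {\sf family} is a proper holomorphic submersion $\cX\to\D$ onto a disc, with coordinate $t$, whose fibres $X_t$ are connected K\"ahler manifolds. By the stability theorem of Kodaira and Spencer, K\"ahler forms $\omega_t$ can locally be chosen to depend smoothly on $t$. The universal cover $\tcX$ has fibres $\tX_t$. The next lemma is standard.

\begin{lemma}
\label{lem.semi}
For each $p$, the set $\{t\;|\;\gd(X_t)\le p\}$ is either countable or all of $\D$.
\end{lemma}
\begin{pf}
Suppose $\gd(X_t)=n-e$ for uncountably many $t$. The Barlet space of compact $e$-cycles in $\tcX$ has countably many irreducible components. Take one containing a reduced irreducible cycle. Its members are connected, so each lies in a fibre. They are homologous, so their volumes are bounded locally in $t$. By Lelong's lower bound for volume their diameters are bounded too. By Bishop's theorem, the members meeting a given compact set form a compact set. Hence the union of all the members is a closed analytic subset of $\tcX$.

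By Baire's theorem, each $\tX_t$ with $\gd(X_t)=n-e$ lies in one of these countably many analytic sets. One of them contains uncountably many fibres, so equals $\tcX$. Thus $\gd(X_t)\le n-e$ for all $t$.
\end{pf}

\subsection{The obstruction to deforming the fibres}
\label{ssect.obs}
Suppose $\gd(X_0)=2<n$. Let $B\subset\hY^\circ$ be a bidisc with coordinates $y=(y_1,y_2)$, and let $U=\hf^{-1}(B)\subset\tX_0$. Write $\cO_j$ for the sheaf $\cO_{\tcX}/(t^{j+1})$ on $U$.

Suppose $y$ lifts to a pair $\tilde y$ of sections of $\cO_{k-1}$ over $U$. The fibres of $\hf$ are compact and connected, so induction on the power of $t$ shows that every section of $\cO_{k-1}$ over $U$ has the form $P(\tilde y,t)$, where $P$ is a polynomial in $t$ with coefficients in $\cO(B)$. Lift $\tilde y$ to sections $y^{(i)}$ of $\cO_k$ on the members $U_i$ of an open cover. Then
\begin{equation}
\label{eq.cocycle}
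y^{(i)}-y^{(j)}=t^kc_{ij},
\end{equation}
and the two components of $c_{ij}$ define classes
$$
o_1,\,o_2\in H^1(U,\cO_U)=H^0(B,R^1\hf_*\cO_U).
$$
They do not depend on $\tilde y$, because the sections $tP(y^{(i)},t)$ of $\cO_k$ agree on overlaps. They both vanish if and only if $y$ lifts to $\cO_k$.

\begin{defin}
The {\sf order of the obstruction} is the supremum $k\in\{1,2,\ldots,\infty\}$ of the integers $j$ such that $y$ lifts to $\cO_{j-1}$.
\end{defin}

The sheaf $R^1\hf_*\cO_U$ is a vector bundle with fibres $H^1(F,\cO_F)$, where $F$ runs through the fibres of $\hf$. So $k$ is unchanged if we replace $B$ by a smaller bidisc, with any coordinates.

\begin{lemma}
\label{lem.unobs}
If $k=\infty$, then $\gd(X_t)\le2$ for all small $t$.
\end{lemma}
\begin{pf}
Let $F$ be the fibre over $y=0$. Its normal bundle in $\tcX$ is trivialised by $d\tilde y_1,d\tilde y_2,dt$, so the Douady space of $\tcX$ has a three-dimensional tangent space at $F$. For each $j$, the map $(\tilde y,t)$ gives a flat family of subspaces over $\C[y_1,y_2,t]/(y_1,y_2,t)^{j+1}$ which induces an isomorphism on tangent spaces. The Douady space is therefore smooth of dimension three at $F$, and its universal family maps to $\tcX$ by a local isomorphism along $F$. So the deformations of $F$ cover a neighbourhood of $F$. Each lies in some $\tX_t$.
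\end{pf}

\section{The base of the $\Gamma$-reduction}
\label{sect.base}

Throughout this section $\gd(X)$ is $1$ or $2$, so $G$ is infinite.

\subsection{Completing the covering}
We may assume $Y\setminus Y^\circ$ is a divisor with simple normal crossings. A small loop around one of its components has finite order in $G$, since on a holomorphic model of $f$ some power of it is the image of a small loop around a divisor. By the Grauert--Remmert theorem, $\hY^\circ\to Y^\circ$ extends to a normal branched covering of $Y$. Let $\hY$ be its minimal resolution. The group $G$ acts properly on $\hY$, and $\hY/G$ is compact and bimeromorphic to $Y$.

Choose a smooth modification $X'\to X$ that maps holomorphically to $\hY/G$. Then $\hf$ extends to an equivariant map $\tX'\to\hY$. It is proper and surjective, with connected fibres. Hence $\hY$ is simply connected. Taking preimages also shows that
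\begin{equation}
\label{eq.large}
\begin{array}{c}
\hbox{no non-empty open subset of $\hY$ is covered by}\\
\hbox{compact irreducible subvarieties of positive dimension.}
\end{array}
\end{equation}
If $\gd(X)=1$, then $\hY$ is the plane or the disc, and $G$ has a subgroup of finite index isomorphic to $\pi_1(C)$ for a compact curve $C$ of positive genus.

\subsection{The two possibilities for a surface}

\begin{propos}
\label{prop.base}
If $\gd(X)=2$, one of the following holds:
\begin{enumerate}
\item $Y$ is projective and $\hY$ carries a nonzero $L^2$ holomorphic $2$-form;
\item $G$ has a subgroup of finite index isomorphic to $\Z^2\times\pi_1(C)$, where $C$ is a compact curve of positive genus.
\end{enumerate}
\end{propos}
\begin{pf}
Let $S=\hY/G$ and let $\Delta$ be the branch divisor, weighted so that $K_S+\Delta$ pulls back to $K_{\hY}$. Then $(S,\Delta)$ is a compact orbifold with orbifold fundamental group $G$. It is K\"ahler, since $S$ has rational singularities and is bimeromorphic to a K\"ahler surface \cite{Fk}.

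Suppose $S$ contains an irreducible curve with negative self-intersection on which $K_S+\Delta$ is negative. Let $D\subset\hY$ be its reduced preimage and $E$ a component of $D$. The stabiliser of $E$ acts cocompactly on the normalisation of $E$, and both $K_{\hY}$ and $D$ have negative degree on the quotient orbifold. By adjunction, so does the canonical bundle of that orbifold. Hence the normalisation is $\mathbb{P}^1$. The inequalities $K_{\hY}\cdot E<0$ and $D\cdot E<0$ now show that $E$ is a $(-1)$-curve meeting no other component of $D$. We contract all the components of $D$. This preserves simple connectedness, (\ref{eq.large}) and the $L^2$ holomorphic $2$-forms, and lowers $b_2(S)$. So we may assume there is no such curve.

By the minimal model and abundance theorems for log surfaces \cite[Thm.~1.1]{Fn}, either $K_S+\Delta$ is semiample, or $-(K_S+\Delta)$ is ample, or $S$ fibres over a curve with $K_S+\Delta$ negative on the fibres. In the second case $G$ is finite \cite[\S4.3]{CC}. In the third the general fibre has finite orbifold fundamental group, contrary to (\ref{eq.large}). So $K_S+\Delta$ is semiample.

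Suppose it is big. Then $Y$ is projective. The orbifold Chern numbers satisfy $3c_2\ge c_1^2>0$, by the orbifold Miyaoka--Yau inequality \cite{KNS}. The $L^2$ index theorem for proper cocompact actions \cite{At,Wa} gives
$$
h^{0,0}_{(2)}-h^{0,1}_{(2)}+h^{0,2}_{(2)}=\frac{c_1^2+c_2}{12}>0,
$$
where the terms on the left are the von Neumann dimensions of the spaces of $L^2$ harmonic forms on $\hY$. The first vanishes because $\hY$ is not compact. So $h^{0,2}_{(2)}>0$, and (1) follows by Serre duality.

Suppose it is not big. We first show that $G$ is virtually torsion free. If $K_S+\Delta$ is torsion, $G$ is virtually abelian \cite[\S4.3]{CC}. Otherwise $S$ fibres over a curve, and the general fibre has virtually abelian orbifold fundamental group. So $G$ has a finitely generated virtually abelian normal subgroup $\Lambda$, with quotient the fundamental group of a compact orbifold curve. Choose a characteristic torsion free subgroup $\Lambda_0$ of finite index in $\Lambda$. An extension of a surface group by a finite group is virtually a surface group. Hence $G/\Lambda_0$ is virtually torsion free, and so is $G$.

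Let $G_1\subset G$ be torsion free of finite index. Then $Y_1=\hY/G_1$ is a minimal K\"ahler surface of Kodaira dimension $0$ or $1$ with infinite fundamental group $G_1$. In the first case it is covered by a torus. In the second it is elliptic. Its Euler number is zero, for otherwise the fibres would have trivial image in $\pi_1(Y_1)$ \cite[Ch.~II, \S2]{FM}, contrary to (\ref{eq.large}). So a finite \'etale cover of $Y_1$ is a principal elliptic bundle. Being K\"ahler, this bundle is topologically trivial \cite[V.5]{BHPV}. In both cases (2) holds.
\end{pf}

\subsection{The cases decided by the fundamental group}

\begin{lemma}
\label{lem.group}
Let $p$ be $1$ or $2$. Suppose a subgroup of finite index in $\Gamma$ maps with finite kernel onto $\Z^{2p-2}\times\pi_1(C)$, where $C$ has genus $g\ge1$. Then every compact K\"ahler manifold $Z$ with fundamental group $\Gamma$ has $\gd(Z)\le p$.
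\end{lemma}
\begin{pf}
We may replace $Z$ by the corresponding finite cover. Its Albanese torus then has dimension $g+p-1$. If $g=1$, the general fibres of the Albanese map have codimension at most $p$, and their components have fundamental groups with finite image in $\Gamma$.

Suppose $g\ge2$. A surjection from $\pi_1(Z)$ onto $\pi_1(C)$ with finitely generated kernel is induced by a holomorphic fibration $Z\to C'$ onto a curve of genus $g$. This is the theorem of Siu and Beauville in the form given in \cite{Cat}. The kernel of ${\rm Alb}\,Z\to{\rm Jac}\,C'$ has dimension $p-1$, so the image of $Z\to C'\times{\rm Alb}\,Z$ has dimension at most $p$. A loop in a general fibre is trivial in both $\pi_1(C)$ and $H_1(Z,\mathbb{Q})$, so it lies in the finite kernel.
\end{pf}

\section{Square integrable holomorphic forms}
\label{sect.forms}

In this section $\Gamma$ is infinite, and $M$ is either $\tX$ with its action of $\Gamma$ or the surface $\hY$ with its action of $G$. We write $\cH=\cH(M)$ for the Hilbert space of holomorphic $2$-forms that are square integrable for an invariant metric. Such forms tend to zero at infinity. The matrix coefficients of the action on $\cH$ tend to zero at infinity in the group, so $\cH$ is either zero or infinite dimensional. On $\tX$, with the lift of a K\"ahler form $\omega$, the elements of $\cH$ are exactly the $L^2$ harmonic $(2,0)$-forms, and they are closed \cite{Gr}.

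\subsection{Producing compact subvarieties}
A {\sf meromorphic field of $r$-planes} assigns to a general point $x\in M$ an $r$-dimensional subspace $\Phi(x)\subset\cH^*$. Near every point of $M$ it is required to be generically spanned by $r$ holomorphic $\cH^*$-valued functions.

\begin{lemma}
\label{lem.compact}
Let $\Phi$ be an equivariant meromorphic field of $r$-planes, with $r\ge1$. Suppose that on some open set $\Phi$ is constant along the leaves of a holomorphic foliation of codimension $p$. Then a non-empty open subset of $M$ is covered by compact irreducible subvarieties of codimension at most $p$.
\end{lemma}
\begin{pf}
Locally, divide the Pl\"ucker coordinates of $\Phi$ by their greatest common divisor. They then generate an invariant coherent ideal. On its normalised blow-up $M'$ the map $\Phi$ is holomorphic. So the orthogonal projection $P_x$ onto $\Phi(x)$ is norm continuous in $x\in M'$, and $P_{gx}=gP_xg^{-1}$.

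Suppose the fibre of $\Phi$ through $x_0$ is not compact. It then contains points $g_jx_j$, where $x_j$ converges to some $x$ and $g_j\to\infty$. As $P_x$ has finite rank, $g_jP_xg_j^{-1}\to0$ weakly. Hence $P_{x_0}=g_jP_{x_j}g_j^{-1}\to0$ weakly, which is absurd. The fibres are therefore compact analytic sets. Their images in $M$ contain open pieces of the general leaves.
\end{pf}

\subsection{Differential conditions on the base}

\begin{propos}
\label{prop.pde}
Suppose that case (1) of Proposition \ref{prop.base} holds. Let $B\subset\hY^\circ$ be a bidisc in which the curves $y_1=c$ are leaves of the lift of a singular holomorphic foliation of $Y$. Write the elements of $\cH(\hY)$ on $B$ as $a\,dy_1\wedge dy_2$. If $Q$ is a nonzero holomorphic differential operator of order at most one on $B$, the dimensions of the spaces
$$
\big\{\,(Qa)|_{y_1=c}\;\big|\;a\,dy_1\wedge dy_2\in\cH(\hY)\,\big\}
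$$
have no finite bound independent of $c$.
\end{propos}
\begin{pf}
Let $\K=\C(Y)$, and let $\K'$ be the field of meromorphic functions on $B$. On $Y$ choose a nonzero rational $2$-form $\sigma$ and independent rational vector fields $\delta,\delta'$, with $\delta$ tangent to the foliation. Define an equivariant meromorphic function $e:\hY\dashrightarrow\cH^*$ by $e(y)(\alpha)=(\alpha/\sigma)(y)$. Let
$$
\cM=\K[\delta]\,e+\K[\delta]\,\delta'e,
$$
where $\K[\delta]$ is the ring of differential operators along the leaves.

Elements of $\cM$ that are independent over $\K$ have independent values at a general point. Indeed, the coefficients of a minimal pointwise relation, normalised so that one of them is $1$, are meromorphic by Cramer's rule and invariant by uniqueness, so they lie in $\K$. In particular such elements are independent over $\K'$.

Since $\K[\delta]$ is a left and right principal ideal domain, $\cM$ is the direct sum of a free module and a module $T$ of finite dimension over $\K$. The values of $T$ form an equivariant meromorphic field of planes. It is constant along the leaves, because $\delta T\subset T$. By Lemma \ref{lem.compact} and (\ref{eq.large}), $T=0$. Thus $\cM$ is free, and by the previous paragraph $\K'\cM$ is free over $\K'[\delta]$.

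The functional $\alpha\mapsto Qa$ has the form
$$
u=q_0e+q_1\delta e+q_2\delta'e\in\K'\cM,
$$
with $q_i\in\K'$ not all zero. Suppose the dimensions in the statement are at most $m$. Then along each leaf $u$ takes values in a subspace of dimension at most $m$, so $u,\delta u,\ldots,\delta^mu$ are dependent over $\K'$. Being a torsion element of a free module, $u$ is zero. Since $e\ne0$, the vector field $q_1\delta+q_2\delta'$ is nonzero, and the line $\C e$ is constant along its integral curves. This again contradicts Lemma \ref{lem.compact} and (\ref{eq.large}).
\end{pf}

\subsection{An energy estimate}
For the rest of this section $M=\tX$ and $n\ge3$. We make no assumption on $\gd(X)$ beyond the infiniteness of $\Gamma$.

\begin{lemma}
\label{lem.energy}
Let $0\ne s\in\cH$ and $\varphi=\log|s|^2$. For real numbers $\mu<\nu$ put
$$
w=\min\Big(1,\max\Big(0,\frac{\varphi-\mu}{\nu-\mu}\Big)\Big).
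$$
There is a constant $C$, depending only on $(X,\omega)$, such that for all $\alpha\in\cH$
$$
\int_{\tX}|\pd w\wedge\alpha|^2\le\frac{C\,\|\alpha\|^2}{\nu-\mu}.
$$
\end{lemma}
\begin{pf}
The curvature of $\Omega^2$ is bounded, so $i\pd\pdol\varphi\ge-C_1\omega$ with $C_1$ independent of $s$. Choose a smooth convex function $\chi$ that vanishes near $-\infty$, with $0\le\chi'\le2$ everywhere and $\chi''\ge1/(\nu-\mu)$ on $[\mu,\nu]$. Since $s$ tends to zero at infinity, $\chi(\varphi)$ is smooth with compact support, and
$$
i\pd\pdol\chi(\varphi)\ge\chi''(\varphi)\,i\pd\varphi\wedge\pdol\varphi-2C_1\omega.
$$
Wedge with the closed positive form $\alpha\wedge\bar\alpha\wedge\omega^{n-3}$ and integrate. The left side gives zero by Stokes' theorem, so
$$
\int\chi''(\varphi)\,|\pd\varphi\wedge\alpha|^2\le C\|\alpha\|^2.
$$
Finally, $\pd w=\pd\varphi/(\nu-\mu)$ where $\mu<\varphi<\nu$, and $\pd w=0$ almost everywhere else.
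\end{pf}

\subsection{Common factors}

\begin{defin}
The space of {\sf common factors} at $x\in\tX$ is
$$
W_x=\{\xi\in T_x^{*1,0}\tX\;|\;\xi\wedge\alpha(x)=0\hbox{ for all }\alpha\in\cH\}.
$$
Let $M^\circ$ be the Zariski open set on which $\dim W_x$ is smallest, and let $\cN\subset TM^\circ$ be the annihilator of $W$. One point of $M^\circ$ is {\sf accessible} from another if it is reached by a finite composition of flows of smooth real vector fields that are tangent to $\cN$ and compactly supported in $M^\circ$.
\end{defin}

We write $B_r$ for the ball of radius $r$ about the origin of a holomorphic chart.

\begin{propos}
\label{prop.sweep}
If $\cH\ne0$, there is no closed coordinate ball $\overline{B}_1\subset M^\circ$ each of whose points is accessible from some point of $B_{1/4}$.
\end{propos}
\begin{pf}
Suppose there is one. By compactness there are finitely many compositions of flows $\phi_j$ such that the sets $\phi_j^{-1}(B_{1/4})$ cover $\overline{B}_1$. Let $L\subset M^\circ$ be a compact set containing the supports of the vector fields. Integration along the flows gives
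$$
\int_{B_1}|w-w\circ\phi_j|^2\le C\int_L\big|dw|_{\cN}\big|^2
$$
for every real locally Lipschitz function $w$. By the definition of $\cN$, there are finitely many $\alpha_i\in\cH$ such that $|dw|_{\cN}|^2\le\sum_i|\pd w\wedge\alpha_i|^2$ on $L$. So if a function $w$ as in Lemma \ref{lem.energy} vanishes on $B_{1/4}$, then
\begin{equation}
\label{eq.poincare}
\int_{B_1}w^2\le\frac{C}{\nu-\mu},
\end{equation}
with $C$ independent of $s$, $\mu$ and $\nu$.

As $\cH$ is infinite dimensional, we may choose $s\ne0$ vanishing to an arbitrarily large order $q$ at the centre. Let $u=\log\sum|s_I|^2$, where the $s_I$ are the coefficients of $s$ in the chart. Then $u$ is plurisubharmonic, and $|u-\varphi|\le C_0$ on $\overline{B}_1$ with $C_0$ independent of $s$. Put $m(r)=\sup_{B_r}u$, and scale $s$ so that $m(1/4)=0$. The Schwarz lemma gives $m(1/2)\ge2q\log2$.

Set $r_0=1/2$ and $r_{j+1}=r_j+m(r_j)^{-1/(4n)}$, and continue as long as $m(r_{j+1})>2m(r_j)$. The increments decrease geometrically, so for large $q$ all these radii are less than $1$. The process stops, since $m(1)$ is finite. We obtain $r\ge1/2$ such that, with $m=m(r)$ and $\varepsilon=m^{-1/(4n)}$,
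$$
r+\varepsilon<1\qquad\hbox{and}\qquad m(r+\varepsilon)\le2m.
$$
Choose $x\in\overline{B}_r$ with $u(x)=m$. On the ball of radius $\varepsilon$ about $x$ we have $u\le2m$, and the mean of $u$ is at least $m$. So $u\ge m/2$ on at least a third of that ball. This set has volume at least a fixed positive multiple of $\varepsilon^{2n}=m^{-1/2}$.

Take $\mu=C_0$ and $\nu=m/2-C_0$. Then $w=0$ on $B_{1/4}$, and $w=1$ on the set just found. By (\ref{eq.poincare}), $m^{-1/2}\le C'/m$ with $C'$ independent of $q$. This is false for large $q$.
\end{pf}

\begin{cor}
\label{cor.factor}
Suppose $\cH\ne0$. Then $W_x\ne0$ for all $x$, and one of the following holds:
\begin{enumerate}
\item $W$ has rank two on $M^\circ$, and $\gd(X)\le2$;
\item $W$ has rank one on $M^\circ$, and $\cN$ is integrable.
\end{enumerate}
\end{cor}
\begin{pf}
If some $W_x$ is zero, then $\cN=TM^\circ$, contrary to Proposition \ref{prop.sweep}. A nonzero $2$-form has at most two independent factors, so the rank is one or two.

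Suppose it is two. Then the elements of $\cH$ are decomposable and pointwise proportional, and evaluation defines an equivariant meromorphic field of lines in $\cH^*$. Where $\alpha\in\cH$ is nonzero it defines a foliation of codimension two. If $g\alpha\in\cH$, closedness gives $dg\wedge\alpha=0$. So the field of lines is constant on the leaves, and Lemma \ref{lem.compact} applies.

Suppose it is one, with local generator $\eta$. If $d\eta|_{\cN}\ne0$ at some point, this complex bilinear form takes all complex values. The real distribution $\cN$ is then bracket generating there. By the Chow--Rashevskii theorem all nearby points are accessible from each other, contrary to Proposition \ref{prop.sweep}.
\end{pf}

\section{Holomorphic families of forms}
\label{sect.fam}

Let $\cX\to\D$ be a family and put $\cH_t=\cH(\tX_t)$. Forms on $\tcX$, and their differentials, are taken relative to $\D$. We shrink $\D$ about $0$ as needed.

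\subsection{A holomorphic structure}
The Koszul--Malgrange theorem \cite{KM} produces holomorphic frames from an integrable $\pdol$-operator. Over a disc there is no integrability condition, and the usual proof works for Hilbert bundles.

\begin{propos}
\label{prop.frame}
Each $\alpha_0\in\cH_0$ extends, linearly in $\alpha_0$, to a relative holomorphic $2$-form $\alpha$ on $\tcX$, in such a way that $\alpha_0\mapsto\alpha|_{\tX_t}$ is an isomorphism $\cH_0\to\cH_t$ for every $t$.
\end{propos}
\begin{pf}
Trivialise $\cX$ smoothly, and choose a smooth family of K\"ahler metrics. The complex $L^2$ $2$-forms on $\tX_t$ then form a fixed topological vector space with a smoothly varying inner product. It has two closed subspaces independent of $t$: the closed forms, and the closure of the differentials of compactly supported forms. The orthogonal projections onto them are smooth in $t$ for the operator norm. So is their difference, the harmonic projection $P_t$. The projection onto type $(2,0)$ is smooth in $t$ and commutes with $P_t$. Hence the $\cH_t$ form a smooth Hilbert bundle.

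Let $\square_t$ be the Laplacian. Because the metrics are lifted from a compact manifold, $1+\square_t$ is a smooth family of isomorphisms between Sobolev spaces. Since $P_t=(1+\square_t)^{-j}P_t$ for all $j$, the family $P_t$ is smooth as a family of operators into every Sobolev space.

A smooth section $\alpha$ of the Hilbert bundle is thus a smooth section of $\Omega^2_{\tcX/\D}$, holomorphic on the fibres. So $\pdol\alpha=d\bar t\otimes\overline\nabla\alpha$ on the total space. The form $\overline\nabla\alpha$ is holomorphic on the fibres because $\pdol^2=0$. It is square integrable because it differs from $\pd\alpha/\pd\bar t$ by an invariant first order operator on the fibres applied to $\alpha$. In a smooth trivialisation of the Hilbert bundle we therefore have
$$
\overline\nabla=\frac{\pd}{\pd\bar t}+\Theta(t),
$$
with $\Theta$ a smooth family of bounded operators.

On a small disc the Cauchy transform $T$ has small norm on bounded functions. Iteration solves $g=1-T(\Theta g)$, with $g$ smooth and invertible. Then $\overline\nabla g=0$, and we put $\alpha=g(t)g(0)^{-1}\alpha_0$.
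\end{pf}

\subsection{The foliation}
\label{ssect.fol}
For the rest of this section $n\ge3$, $\gd(X_0)=2$, and case (1) of Proposition \ref{prop.base} holds for $X_0$. The fibres of $\hf$ have constant volume, so an element of $\cH(\hY)$ pulls back to an $L^2$ form on $\tX_0^\circ$, which extends holomorphically to $\tX_0$. Thus $\cH(\hY)\subset\cH_0$, and every $\cH_t$ is nonzero.

Define $W_x$ for $x\in\tX_t\subset\tcX$ using $\cH_t$. By Proposition \ref{prop.frame},
$$
\Sigma=\{x\in\tcX\;|\;\dim W_x\ge2\}
$$
is analytic. If $\Sigma=\tcX$, Corollary \ref{cor.factor} gives $\gd(X_t)\le2$ for all $t$. Until the end of the section we assume $\Sigma\ne\tcX$.

The common factors now define a $\Gamma$-invariant saturated subsheaf of rank one in $\Omega^1_{\tcX/\D}$. It is invertible. A local generator $\eta$ vanishes only in codimension at least two, so it does not vanish identically on $\tX_0$. By Corollary \ref{cor.factor}, $\eta\wedge d\eta=0$.

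Fix $0\ne\beta_0\in\cH(\hY)$, with extension $\beta$. Let $u_1,u_2$ be general algebraically independent rational functions on $Y$. Since $\eta\wedge\beta_0=0$, the restriction of $\eta$ to $\tX_0$ is proportional to $du_1+g\,du_2$ for some meromorphic function $g$ on $X_0$. Integrability says $dg\wedge du_1\wedge du_2=0$, so $g$ comes from $Y$. Therefore $\eta|_{\tX_0}$ defines the pull-back of a singular foliation of $Y$.

Choose $x\in\tX_0^\circ$ with
\begin{equation}
\label{eq.choice}
\eta(x)\ne0,\qquad\beta_0(x)\ne0,\qquad x\notin\overline{\Sigma\setminus\tX_0}.
\end{equation}
Each condition removes a proper analytic subset of $\tX_0$. Near $x$ there are coordinates $(z,\zeta,t)$, centred at $x$, in which $\eta$ is a multiple of $dz$. On $\tX_0$ the function $z$ is pulled back from the base. We take it as the coordinate $y_1$ on a small bidisc $B$ about $\hf(x)$. Let $U=\hf^{-1}(B)$, let $F$ be the fibre through $x$, and let $\widetilde U$ be the universal cover of $U$. A {\sf germ along $\widetilde U$} is a section over $\widetilde U$ of the inverse image of the sheaf $\cO_{\tcX}$.

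Near $U$ the form $\beta$ is closed, nonzero and divisible by $\eta$. Its kernel is a regular foliation of dimension $n-2$, whose leaves in $U$ are the fibres of $\hf$. The function $z$ is constant on its local leaves. Continuing along these leaves, we extend $z$ to a germ along $\widetilde U$ with $dz\ne0$. By analytic continuation, $dz\wedge\alpha=0$ for all the forms $\alpha$ of Proposition \ref{prop.frame}. For $\gamma\in\pi_1(U)=\pi_1(F)$, the germ $z\circ\gamma$ is another first integral of the same foliation. So
$$
z\circ\gamma=g_\gamma(z,t),\qquad g_\gamma(z,0)=z.
$$
The maps $g_\gamma$ form the {\sf holonomy} along $F$.

\subsection{The holonomy}
If all the $g_\gamma$ are the identity, put $l=\infty$. Otherwise define $l\ge1$ by
$$
g_\gamma(z,t)=z+t^lh_\gamma(z)+O(t^{l+1}),
$$
with some $h_\gamma\ne0$. The map $\gamma\mapsto h_\gamma$ is additive.

\begin{lemma}
\label{lem.real}
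If $l<\infty$, then $h_\gamma=\lambda(\gamma)\,h$ for a holomorphic function $h$ and a nonzero class $\lambda\in H^1(F,\R)$.
\end{lemma}
\begin{pf}
Suppose $h_{\gamma_1}(c)$ and $h_{\gamma_2}(c)$ are independent over $\R$ for some $c$ near $0$. In the coordinates $(z,\zeta)$ on $\tX_t$, take the closed ball of small radius $\rho$ about $(c,0)$. By (\ref{eq.choice}) it misses $\Sigma$ for all small $t\ne0$.

Every direction in $\C$ makes an acute angle, bounded away from $\pi/2$, with one of the four numbers $\pm t^lh_{\gamma_i}(c)$. Take $\rho$, and then $t\ne0$, small enough. Whenever $\rho/5\le|z-c|\le\rho$, one of the four maps $g_{\gamma_i}^{\pm1}$ then decreases $|z-c|$ by at least a fixed positive multiple of $|t|^l$.

The points $(z,\zeta)$, $(z,0)$ and $(g_{\gamma_i}^{\pm1}(z,t),0)$ lie on one leaf of the regular foliation $dz=0$ in $\tX_t$. This leaf is not contained in $\Sigma$, so it stays connected when $\Sigma$ is removed. The three points are therefore accessible from each other. After finitely many steps, every point of the ball reaches the concentric ball of radius $\rho/4$. This contradicts Proposition \ref{prop.sweep} for $X_t$.

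So if $h=h_{\gamma_0}\ne0$, each meromorphic function $h_\gamma/h$ is real on an open set. It is therefore a real constant.
\end{pf}

If $l<\infty$, we pass to a smaller bidisc on which $h\ne0$, and replace $z$ by $\int dz/h(z)$ and $y_1$ accordingly. Then
\begin{equation}
\label{eq.normal}
g_\gamma(z,t)=z+t^l\lambda(\gamma)+O(t^{l+1}).
\end{equation}

\begin{lemma}
\label{lem.order}
The order $k$ of the obstruction satisfies $k\le l$.
\end{lemma}
\begin{pf}
Suppose $l<\infty$ and $k\ge l$. Modulo $t^l$, the germ $z$ is a single-valued lift of $y_1$. By (\ref{eq.normal}), the obstruction to lifting it one step further restricts on a fibre to the image of $\pm\lambda$ under $H^1(F,\R)\to H^1(F,\cO_F)$. This map is injective because $F$ is K\"ahler. So $k=l$.
\end{pf}

\subsection{Periods}

\begin{propos}
\label{prop.vanish}
Under the assumptions of \S\ref{ssect.fol}, $k=\infty$.
\end{propos}
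\begin{pf}
Suppose $k$ is finite. Let $\alpha_0=a\,dy_1\wedge dy_2\in\cH(\hY)$, with extension $\alpha$. Since $\alpha$ is closed and divisible by $dz$, we have $\alpha=dz\wedge\theta$, where $\theta$ is a closed $1$-form along the leaves of $dz=0$. The leaves in $\widetilde U$ are simply connected. Integrating $\theta$ from a fixed holomorphic transversal gives a germ $A$ along $\widetilde U$, linear in $\alpha_0$, with
$$
\alpha=dz\wedge dA,\qquad A|_{t=0}=A_0(y),\qquad\pd_2A_0=a.
$$
Here $\pd_i=\pd/\pd y_i$.

The form $\alpha$ is invariant under each $\gamma\in\pi_1(F)$. So $(\pd g_\gamma/\pd z)\,(A\circ\gamma)-A$ is constant on the leaves, and it vanishes at $t=0$. By (\ref{eq.normal}) and Lemma \ref{lem.order}, $\pd g_\gamma/\pd z\equiv1$ modulo $t^{k+1}$. This also holds if $l=\infty$. Hence
$$
A\circ\gamma-A\equiv\sum_{j=1}^kt^jp_{\gamma,j}(z)\pmod{t^{k+1}},
$$
with holomorphic functions $p_{\gamma,j}$ that are linear in $\alpha_0$.

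Choose $m$ generators of $\pi_1(F)$, and fix a value $c$ of $y_1$. The conditions $p_{\gamma,j}(c)=0$, for all generators $\gamma$ and $1\le j\le k$, define a subspace $V_c\subset\cH(\hY)$ of codimension at most $km$.

\smallskip
\underline{Claim:} if $\alpha_0\in V_c$, then
\begin{equation}
\label{eq.key}
o_1\,\pd_1A_0+o_2\,\pd_2A_0=0\qquad\hbox{on the curve }y_1=c.
\end{equation}

\underline{Proof:} Since $k\le l$, the ideal $J=(t(z-c),t^{k+1})$ is invariant under $\pi_1(F)$. By the definition of $V_c$, the germ $A$ is single-valued modulo $J$. In \S\ref{ssect.obs} take $\tilde y_1=z$ modulo $t^k$. Let $A_i$ be a branch of $A$ on $U_i$, and write
$$
A_i-A_0(y^{(i)})=t\,b_i\quad\hbox{in }\cO_k,\qquad b_i\in\cO_{k-1}(U_i).
$$
By (\ref{eq.cocycle}), $t(b_j-b_i)\equiv t^k\,dA_0(c_{ij})$ modulo $J$. That is,
$$
b_j-b_i=t^{k-1}dA_0(c_{ij})\qquad\hbox{in }\cO_{k-1}/(z-c).
$$
Modulo $(t^{k-1},z-c)$ the $b_i$ therefore glue to a section over $\hf^{-1}\{y_1=c\}$. As in \S\ref{ssect.obs}, this section has the form $P(\tilde y_2,t)$, which also makes sense modulo $t^k$. After subtracting it we have $b_i=t^{k-1}b_i'$ modulo $z-c$. Thus $dA_0(c_{ij})=b_j'-b_i'$ on $\hf^{-1}\{y_1=c\}$. Restricting to each fibre of $\hf$ gives (\ref{eq.key}). $\lozenge$

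\smallskip
Since $(o_1,o_2)\ne0$, some holomorphic linear functional on $R^1\hf_*\cO_U$ takes it to a pair of functions $(v_1,v_2)\ne0$. If $v_1=0$, let $Q$ be multiplication by $v_2$. Otherwise shrink $B$ so that $v_1$ has no zeros, and put
$$
Qa=\pd_1a+\pd_2\Big(\frac{v_2}{v_1}\,a\Big)=\pd_2\Big(\pd_1A_0+\frac{v_2}{v_1}\,\pd_2A_0\Big).
$$
In either case $Q$ is nonzero and independent of $c$ and $\alpha_0$. By (\ref{eq.key}), $Qa$ vanishes on $y_1=c$ whenever $\alpha_0\in V_c$. So the spaces in Proposition \ref{prop.pde} have dimension at most $km$. The curves $y_1=c$ are leaves of a foliation lifted from $Y$, by \S\ref{ssect.fol}, so this contradicts that proposition.
\end{pf}

\section{Deformation invariance}

\subsection{The main result}

\begin{theorem}
\label{thm.main}
Let $\cX\to\D$ be a family of compact K\"ahler manifolds. If $\gd(X_t)\le2$ for one value of $t$, then $\gd(X_t)$ is independent of $t$.
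\end{theorem}
\begin{pf}
Let $p\le2$ be the smallest value of $\gd(X_t)$. We may assume it is taken at $t=0$. By Lemma \ref{lem.semi} it suffices to show that $\gd(X_t)\le p$ for all small $t$. This is clear if $p=0$, when $\Gamma$ is finite, and if $p=n$.

If $p=1$, or if $p=2$ and case (2) of Proposition \ref{prop.base} holds, we apply Lemma \ref{lem.group}. There remains the situation of \S\ref{ssect.fol}. If $\Sigma=\tcX$, we apply Corollary \ref{cor.factor}. Otherwise we apply Proposition \ref{prop.vanish} and Lemma \ref{lem.unobs}.
\end{pf}

\begin{cor}
\label{cor.three}
The $\Gamma$-dimension is constant in every family of compact K\"ahler threefolds.
\end{cor}
\begin{pf}
Either every member has $\Gamma$-dimension three, or Theorem \ref{thm.main} applies.
\end{pf}

Both statements hold over any connected complex base, since any two of its points are joined by a chain of holomorphic discs.

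\subsection{Two examples}
The first example shows that Theorem \ref{thm.main} is not a statement about groups. Similar examples appear in Claudon's work.

\begin{example}
\label{ex.group}
In an abelian fourfold take a smooth ample divisor $T$, and a smooth surface $S$ cut out on $T$ by another ample divisor. By the Lefschetz theorem, the threefolds $S\times\mathbb{P}^1$ and $T$ both have fundamental group $\Z^8$. Their $\Gamma$-dimensions are $2$ and $3$.
\end{example}

The second shows that compact fibres in an infinite covering need not deform. The obstruction cannot be removed by a local argument alone.

\begin{example}
Let $E$ be an elliptic curve. The covering $\C\times E$ of $E\times E$ is fibred by compact curves. For a general nearby torus the corresponding covering is $\C^\times\times\C^\times$, which contains none.
\end{example}

\noindent{\bf A Question.}
Suppose $\gd(X_0)=p\ge3$ and the covering $\hY^\circ$ carries a nonzero $L^2$ holomorphic $p$-form. Does the method above show that the fibres of the $\Gamma$-reduction deform? The proofs of Lemma \ref{lem.energy} and Propositions \ref{prop.sweep} and \ref{prop.frame} apply to $p$-forms for every $p<n$. What is special to $p=2$ is that division by a common factor leaves a $1$-form, whose primitive is a function.

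\end{document}
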